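# Mean curvature flow has a unit-density BV solution from every set of finite perimeter

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension, every set of finite perimeter is the initial datum of a global solution of mean curvature flow in the sense of Luckhaus and Sturzenhecker, whose reduced boundaries form a unit-density Brakke flow. We assume neither convergence of energies nor non-fattening. The solutions form an order-preserving semigroup. The result holds for every $C^1$ strictly convex surface tension and every continuous mobility.

## 1. Introduction

### The problem

Let $d\ge2$. Let $\sigma,m:\mathbb R^d\to[0,\infty)$ be continuous, positively $1$-homogeneous and positive away from $0$. Assume that $\sigma$ is $C^1$ away from $0$ and that $\{\sigma\le1\}$ is strictly convex. We study the motion $V=-m(\nu)H_\sigma$. Ordinary mean curvature flow is the case $\sigma=m=|\cdot|$.

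Let $X$ be the family of sets of finite perimeter in $\mathbb R^d$, modulo null sets. For $E\in X$ with outer normal $\nu$, put
$$\mu_E=\mathcal H^{d-1}\llcorner\partial^*E,\qquad P(E;\phi)=\int\phi\,\sigma(\nu)\,d\mu_E,\qquad P(E)=P(E;1).$$

**Definition.** Let $(E_t)_{t\ge0}$ be an $L^1_{\rm loc}$-continuous curve in $X$. Write $\mu=\mu_{E_t}\,dt$ and $Q_{s,t}=\mathbb R^d\times[s,t]$. The curve is a *matching flow* if there is $V\in L^2(\mu)$ such that, for all $0\le s<t$ and all $C^1_c$ test functions $\zeta$, $\xi$ and $\phi\ge0$ on $Q_{s,t}$,

$$\Big[\int_{E_r}\zeta(\cdot,r)\,dx\Big]_{r=s}^{t}=\int_s^t\!\!\int_{E_r}\partial_t\zeta\,dx\,dr+\int_{Q_{s,t}}\zeta V\,d\mu,\tag{1}$$

$$\int_{Q_{s,t}}\big(\sigma(\nu)\operatorname{div}\xi-\nu\cdot\nabla\xi\,D\sigma(\nu)\big)\,d\mu=-\int_{Q_{s,t}}\frac{V}{m(\nu)}\,\nu\cdot\xi\,d\mu,\tag{2}$$

$$\Big[P(E_r;\phi(\cdot,r))\Big]_{r=s}^{t}\le\int_{Q_{s,t}}\Big(\sigma(\nu)\partial_t\phi+V\,D\sigma(\nu)\cdot\nabla\phi-\phi\frac{V^2}{m(\nu)}\Big)d\mu,\tag{3}$$

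$$P(E_t)+\int_{Q_{s,t}}\frac{V^2}{m(\nu)}\,d\mu\le P(E_s).\tag{4}$$

Here $\xi$ is vector-valued and $(\nabla\xi)_{ij}=\partial_j\xi_i$.

Conditions (1) and (2) define the *BV solutions* of Luckhaus and Sturzenhecker [LS], and (4) is the sharp dissipation inequality. Conditions (2) and (3) say that $\partial^*E_t$, with multiplicity one, is a Brakke flow.

The existence theorem of [LS] is conditional: it assumes that the time-integrated perimeters of the approximations converge to that of the limit. Whether BV solutions exist for all initial sets has remained open. So has the corresponding question for Ilmanen's matching motions [I].

### Best previous results

* **Conditional results.** Under an energy convergence assumption, BV solutions also arise from the Allen–Cahn equation [LaS], including its anisotropic version [LStU].
* **Weaker solutions.** For general data one obtains a set coupled to a varifold, which may have higher multiplicity or mass away from $\partial^*E_t$. See Ilmanen [I], Stuvard–Tonegawa [ST] and Hensel–Laux [HL]. De Gennaro and Stuvard [DS] recently proved this for the scheme of [LS] when $d\le7$.
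* **Special data.** The excess mass can be excluded for mean convex sets [DL], for almost every level set of a level set flow [ES, UL], and for data of entropy below two [DS]. For smooth closed surfaces in $\mathbb R^3$, Bamler and Kleiner [BK] prove that the innermost and outermost flows have multiplicity one.
* **Non-fattening data.** Ilmanen [I] constructs a unit-density Brakke flow when the level set flow does not fatten. The strongest result of this kind is by Antonini, De Rosa, Morini and Stuvard [ADMS, Theorem C]. For norms $\sigma,m$, with $\sigma$ as above, they obtain a BV and unit-density Brakke flow provided $E_0$ is non-fattening in measure. The initial datum is attained if $|\partial E_0|=0$.

Fattening does occur, even from smooth closed surfaces [IW].

### What is new

**Theorem 1.** *There are maps $S_t:X\to X$, $t\ge0$, such that:*

1. *$S_0=\mathrm{id}$ and $S_{s+t}=S_tS_s$;*
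2. *$E\subset E'$ implies $S_tE\subset S_tE'$;*
3. *for every $E\in X$, the curve $(S_tE)_{t\ge0}$ is a matching flow.*

Thus no hypothesis on the initial set is needed beyond finite perimeter. The existence statement is new already for $\sigma=m=|\cdot|$.

**Corollary 2.** *Let $\sigma=m=|\cdot|$.*

*(a) Every $E\in X$ is the initial datum of a BV solution which, for almost every $t$, is a smooth mean curvature flow near $(x,t)$ for $\mathcal H^{d-1}$-almost every $x\in\operatorname{spt}\mu_{E_t}$.*

*(b) For every $u_0\in BV(\mathbb R^d;\mathbb Z)$ there is an $L^1$-continuous curve $u_t\in BV(\mathbb R^d;\mathbb Z)$ starting from $u_0$, locally BV in space-time, such that $(|Du_t|)_{t\ge0}$ is an integral Brakke flow.*

In Ilmanen's language, (b) says that every integral cycle of codimension one and finite mass in $\mathbb R^d$ admits a matching motion.

We do not claim energy convergence for the unmodified scheme of [LS], nor multiplicity one for all tangent flows. Crystalline tensions are not treated. The construction uses the axiom of choice.

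### The method

The strategy has a parallel in the work of Lin and Santambrogio [LiS] on the total variation Wasserstein flow. They faced a convergence theorem of Carlier and Poon [CP] that was conditional on a minimum principle for the scheme. Instead of proving that principle, they *force a lower bound on the approximations, at a cost that vanishes in the limit, and prove the minimum principle for the limiting evolution*. We follow a broadly similar pattern for sets; the estimates needed here are different from theirs.

Ilmanen observed that excess mass can be discarded by restarting the approximation from the current set [I]; see also [ADMS]. This works if restarting does not change the evolution, which is why non-fattening is assumed there. We show that the following minimum principle can replace uniqueness:
$$G\subset S_sE\quad\Longrightarrow\quad S_tG\subset S_{s+t}E.\tag{MP}$$

The comparison principle for approximate solutions $u_n$ does not give (MP). The inequality $\chi_G\le\lim u_n(s)$ is not a lower bound on $u_n(s)$, and under fattening arbitrarily small errors are amplified. We therefore impose the lower bound artificially, replacing $u_n(s)$ by $\max\{u_n(s),b_n\}$, where $b_n$ approximates $\chi_G$.

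Section 3 shows that the cost of doing this vanishes. Section 4 deduces (MP) and then the semigroup property. Sections 5 and 6 carry out the restart and pass to the limit.

## 2. The approximating equation

This section collects standard facts. Constants $C$ depend only on $d,\sigma,m$, while $c_n,C_n>0$ may also depend on $n$.

Put $F=\sigma^2/2$ and $\beta=\sigma/m$. Choose smooth $F_n,\beta_n$ on $\mathbb R^d$ with
$$F_n(0)=0,\quad DF_n(0)=0,\quad c_nI\le D^2F_n\le C_nI,\quad C^{-1}\le\beta_n\le C,$$
$$|DF_n(p)-DF(p)|+|p|\,|\beta_n(p)-\beta(p)|\le\frac{1+|p|}{n}.\tag{5}$$

For $\beta_n$, mollify $\beta$. For $F_n$, start from
$$\delta|p|^2+\min_q\Big(F(q)+\frac{|p-q|^2}{2\delta}\Big).$$
This function is $2$-homogeneous, uniformly convex and $C^{1,1}$. As $\delta\to0$, its gradient tends to $DF$ uniformly on the unit sphere. Take $\delta$ small, mollify at scale $\delta^2$, and subtract the tangent affine function at $0$.

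Let $W(s)=18s^2(1-s)^2$ and $\Psi(s)=3s^2-2s^3$, so that $\Psi'=\sqrt{2W}$ on $[0,1]$. On measurable functions $\mathbb R^d\to[0,1]$ we use the bounded metric
$$\operatorname{dist}(a,b)=\int|\Psi(a)-\Psi(b)|\,e^{-|x|}\,dx,$$
which induces $L^1_{\rm loc}$ convergence. We identify sets with their characteristic functions.

Let $Y$ be the lattice of Lipschitz functions $u:\mathbb R^d\to[0,1]$ with $\int(|\nabla u|^2+W(u))<\infty$. Throughout, $\varepsilon=1/n$ and $p=-\nabla u$. Define
$$e_n(u)=\varepsilon F_n(p)+\frac{W(u)}{\varepsilon}\ge0,\qquad\mathcal E_n(u;\phi)=\int\phi\,e_n(u)\,dx,\qquad\mathcal E_n(u)=\mathcal E_n(u;1).$$
With $\vee=\max$ and $\wedge=\min$, we have almost everywhere
$$e_n(a\vee b)+e_n(a\wedge b)=e_n(a)+e_n(b).\tag{6}$$

Let $\bar e_n$ be the same density with $F$ in place of $F_n$, and let $\rho=\sqrt\varepsilon\,\sigma(p)-\sqrt{2W(u)/\varepsilon}$. Expanding the square and using (5), we get
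$$\bar e_n(u)=\sigma(-\nabla\Psi(u))+\tfrac12\rho^2,\qquad|e_n(u)-\bar e_n(u)|\le\tfrac Cn\big(1+\bar e_n(u)\big).\tag{7}$$

Let $\Phi$ be the set of $1$-Lipschitz functions $\mathbb R^d\to[0,1]$. It is compact under locally uniform convergence and invariant under $\phi\mapsto1-\phi$.

The next lemma is the Modica–Mortola theorem; see [Bo] for the anisotropic case.

**Lemma 3.** *Let $v_n\in Y$, where $n$ runs through any infinite set of indices.*

*(a) If $\mathcal E_n(v_n)$ is bounded, then $(v_n)$ is relatively compact and its limit points belong to $X$.*

*(b) If $v_n\to G\in X$ and $\phi_n\to\phi$ in $\Phi$, then $\liminf\mathcal E_n(v_n;\phi_n)\ge P(G;\phi)$.*

*(c) If moreover $\mathcal E_n(v_n)\to P(G)$, then $\mathcal E_n(v_n;\phi_n)\to P(G;\phi)$.*

*(d) For every $G\in X$ there are $b_n\in Y$, $n\in\mathbb N$, with $b_n\to G$ and $\mathcal E_n(b_n)\to P(G)$.*

*Proof.* For $0\le\psi\in C_c$, the functional $w\mapsto\int\psi\,\sigma(-Dw)$ is lower semicontinuous in $L^1_{\rm loc}$.

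(a) By (7), $\Psi(v_n)$ is bounded in $BV_{\rm loc}$, and $\int W(v_n)\to0$. So limit points exist and are characteristic functions. Their perimeter is finite by (7) and lower semicontinuity.

(b) Take $\psi=\zeta(\phi-\eta)_+$, with $\eta>0$ and a cutoff $0\le\zeta\le1$. Then $\psi\le\phi_n$ for large $n$, so the lower limit is at least $P(G;\psi)$ by (7). Let $\eta\downarrow0$ and $\zeta\uparrow1$.

(c) Apply (b) to $\phi_n$ and to $1-\phi_n$.

(d) Suppose first that $\partial G$ is smooth and compact, with signed distance $d_G$ negative inside. Let $q:\mathbb R\to[0,1]$ be Lipschitz and nondecreasing, equal to $0$ near $-\infty$ and to $1$ near $+\infty$. Set
$$b_n=q\Big(\frac{-d_G}{\varepsilon\,\sigma(\nabla d_G)}\Big)$$
near $\partial G$, and $b_n=\chi_G$ elsewhere. In normal coordinates one finds
$$\mathcal E_n(b_n)\to P(G)\int_{\mathbb R}\big(\tfrac12q'^2+W(q)\big).$$
The infimum of the last integral is $\int_0^1\sqrt{2W}=1$.

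For general $G\in X$, either $G$ or its complement has finite measure. So $G$ can be approximated in $L^1$ and in Euclidean perimeter by sets with smooth compact boundary [M, Theorem 13.8]. By Reshetnyak's continuity theorem, $P$ converges too. A diagonal argument concludes. ∎

We use the Allen–Cahn equation
$$\varepsilon\beta_n(p)\,\partial_tu=-\varepsilon\operatorname{div}DF_n(p)-W'(u)/\varepsilon.\tag{8}$$
Direct differentiation shows that smooth solutions satisfy
$$\partial_te_n(u)=-\operatorname{div}\big(\varepsilon\,\partial_tu\,DF_n(p)\big)-\varepsilon\beta_n(p)(\partial_tu)^2,\tag{9}$$
$$\operatorname{div}\big(e_n(u)I-\varepsilon\,p\otimes DF_n(p)\big)=\varepsilon\beta_n(p)\,\partial_tu\;p,\tag{10}$$
where the divergence of a matrix is taken row by row.

**Lemma 4.** *Equation (8) defines an order-preserving semigroup $A^n_t$ on $Y$. Each orbit $u(t)=A^n_tu_0$ is continuous up to $t=0$, is smooth for $t>0$, and has bounded spatial gradient on bounded time intervals. It satisfies*
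$$\mathcal E_n(u(t))+\int_0^t\!\!\int\varepsilon\beta_n(p)(\partial_tu)^2\le\mathcal E_n(u_0).\tag{11}$$
*Also, $\mathcal E_n(u(t);\phi)\to\mathcal E_n(u_0;\phi)$ as $t\downarrow0$, for every $\phi\in\Phi$.*

*Proof.* Equation (8) has the form $\partial_tu=a_{ij}(\nabla u)\partial_{ij}u+b(u,\nabla u)$, with smooth coefficients and $(a_{ij})$ bounded and uniformly elliptic. We use the following classical consequences of the Hölder gradient estimate and Schauder theory [LSU, Chapters IV and VI].

* Data with bounded derivatives of all orders have a local solution of the same kind, which continues as long as $u$ and $\nabla u$ stay bounded.
* Bounds for $u$ and $\nabla u$ on $[0,T]$ give bounds for all derivatives on $[\delta,T]$, for each $\delta>0$.

The difference of two such solutions solves a linear parabolic equation with bounded coefficients, so comparison holds. In particular $0\le u\le1$ is preserved. The zeroth-order coefficient is then bounded by $C_n$, so
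$$\|u(t)-\tilde u(t)\|_\infty\le e^{C_nt}\|u_0-\tilde u_0\|_\infty.$$
Applied to translates, this bounds $\nabla u$, and solutions are global. By mollifying the data, the semigroup extends to Lipschitz data, with the stated regularity and comparison.

For smooth data, multiply (9) by $\omega=e^{-\lambda|x|}$, $0<\lambda<1$. Since $|DF_n|^2\le C_nF_n$, the inequalities of Young and Gronwall give
$$\mathcal E_n(u(t);\omega)+(1-\lambda)\int_0^t\!\!\int\omega\,\varepsilon\beta_n(p)(\partial_tu)^2\le e^{C_n\lambda t}\,\mathcal E_n(u_0;\omega).$$
This passes to $u_0\in Y$, by Fatou's lemma on the left and dominated convergence on the right. Letting $\lambda\downarrow0$ gives (11), and hence $u(t)\in Y$.

Finally, $\mathcal E_n(u(t);\phi)$ and $\mathcal E_n(u(t);1-\phi)$ are lower semicontinuous at $t=0$, by convexity of $F_n$. Their sum is at most $\mathcal E_n(u_0)$, so both are continuous there. ∎

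## 3. Artificial lower bounds

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. **In this section all limits in $n$ are taken along $\mathcal U$.** Lemma 3 applies to such limits. Indeed, finitely many $\mathcal U$-convergent sequences in metric spaces converge to the same limits along a common ordinary subsequence.

Call $(b_n)\subset Y$ *well prepared for* $G\in X$ if $b_n\to G$ and $\mathcal E_n(b_n)\to P(G)$.

### The cost of a jump

For $a,b\in Y$ let
$$\Delta_n(a,b)=\sup_{\phi\in\Phi}\big[\mathcal E_n(b;\phi)-\mathcal E_n(a;\phi)\big]\in[0,\mathcal E_n(b)].$$
This quantity satisfies the triangle inequality. By (6),
$$\Delta_n(c,c\vee b)=\Delta_n(c\wedge b,b).\tag{12}$$
Define the cost of a jump from $a$ to $b$ by
$$\kappa_n(a,b)=\operatorname{dist}(a,b)+\max\Big\{\Delta_n(a,b),\ \sup_{c\in Y,\ c\ge a}\Delta_n(c,c\vee b)\Big\}.$$
The last term pays in advance for imposing the lower bound $b$ on any state above $a$. The cost is finite by (12), and $\kappa_n(a,a)=0$.

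**Lemma 5.**

*(a) If $a_n\in Y$, $a_n\to G$, and $(b_n)$ is well prepared for $G$, then $\kappa_n(a_n,b_n)\to0$.*

*(b) If $c\ge a_1\vee a_2$, then $\kappa_n(c,c\vee b_1\vee b_2)\le\kappa_n(a_1,b_1)+\kappa_n(a_2,b_2)$.*

*(c) If $(b_n)$ and $(b_n')$ are well prepared for $E$ and $E'$, and $E\subset E'$, then $(b_n\vee b_n')$ is well prepared for $E'$.*

*Proof.* (a) We first show that $\Delta_n(v_n,b_n)\to0$ whenever $v_n\to G$. Choose $\phi_n\in\Phi$ attaining the supremum up to $1/n$, and let $\phi=\lim\phi_n$. By Lemma 3(b) and (c),
$$\lim\Delta_n(v_n,b_n)\le P(G;\phi)-P(G;\phi)=0.$$
This applies to $v_n=a_n$.

Next choose $c_n\ge a_n$ attaining the supremum in $\kappa_n(a_n,b_n)$ up to $1/n$. Since $a_n\wedge b_n\le c_n\wedge b_n\le b_n$, we have $c_n\wedge b_n\to G$. By (12), $\Delta_n(c_n,c_n\vee b_n)\to0$.

(b) Put $\hat c=c\vee b_1\vee b_2$. Pointwise,
$$0\le\Psi(\hat c)-\Psi(c)\le|\Psi(b_1)-\Psi(a_1)|+|\Psi(b_2)-\Psi(a_2)|.$$
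For every $c'\ge c$,
$$\Delta_n(c',c'\vee\hat c)\le\Delta_n(c',c'\vee b_1)+\Delta_n\big(c'\vee b_1,(c'\vee b_1)\vee b_2\big).$$
Here $c'\ge a_1$ and $c'\vee b_1\ge a_2$. So the two terms are bounded by the suprema in $\kappa_n(a_1,b_1)$ and $\kappa_n(a_2,b_2)$. The choice $c'=c$ also bounds $\Delta_n(c,\hat c)$.

(c) We have $b_n\vee b_n'\to E'$ and $b_n\wedge b_n'\to E$. By (6) and Lemma 3(b),
$$P(E')\le\lim\mathcal E_n(b_n\vee b_n')\le P(E)+P(E')-P(E).\qquad∎$$

### Paths with jumps

An *$n$-path* is a map $u:[0,\infty)\to Y$ for which there are times $0=t_0<\dots<t_N<t_{N+1}=\infty$ with
$$u(t)=A^n_{t-t_i}u(t_i)\qquad\text{for }t_i\le t<t_{i+1}.$$
Its cost is the finite sum
$$K_n(u)=\sum_{t>0}\kappa_n(u(t-),u(t)).$$
We write $\dot u$ for the time derivative between jumps. By (11), for $s<t$,
$$\mathcal E_n(u(t))+\int_s^t\!\!\int\varepsilon\beta_n(p)\dot u^2\le\mathcal E_n(u(s))+K_n(u).\tag{13}$$
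Between jumps, $|\partial_t\Psi(u)|=\sqrt{2W(u)/\varepsilon}\,\sqrt\varepsilon|\dot u|$. So Cauchy–Schwarz gives
$$\operatorname{dist}(u(s),u(t))\le C\sqrt{t-s}\,\big(\mathcal E_n(u(0))+K_n(u)\big)+K_n(u).\tag{14}$$
On curves we use the metric $\operatorname{Dist}(u,v)=\sup_{t\ge0}e^{-t}\operatorname{dist}(u(t),v(t))$.

A sequence $(u_n)$ of $n$-paths is *admissible for* $E\in X$ if $(u_n(0))$ is well prepared for $E$ and $K_n(u_n)\to0$. By (13) and Lemma 3(a), the limit $\gamma(t)=\lim u_n(t)\in X$ then exists for every $t$. By (14), $\operatorname{Dist}(u_n,\gamma)\to0$. Moreover,
$$\gamma(0)=E,\qquad P(\gamma(t))\le P(E),\qquad\operatorname{dist}(\gamma(s),\gamma(t))\le CP(E)|t-s|^{1/2}.\tag{15}$$
Let $\mathcal F(E)$ be the set of all these limits. Write $\gamma\le\gamma'$ if $\gamma(t)\subset\gamma'(t)$ for all $t$.

**Proposition 6.**

*(F1) $\mathcal F(E)$ is nonempty and compact.*

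*(F2) Let $\gamma\in\mathcal F(E)$, $s>0$ and $\gamma'\in\mathcal F(\gamma(s))$. Then the curve equal to $\gamma$ on $[0,s)$ and to $\gamma'(\cdot-s)$ on $[s,\infty)$ belongs to $\mathcal F(E)$. More precisely, gluing the corresponding admissible sequences at time $s$ gives an admissible sequence.*

*(F3) If $E\subset E'$, $\gamma\in\mathcal F(E)$ and $\gamma'\in\mathcal F(E')$, then some $\gamma''\in\mathcal F(E')$ satisfies $\gamma''\ge\gamma$ and $\gamma''\ge\gamma'$.*

*Proof.* (F1) The paths $A^n_tb_n$, with $b_n$ from Lemma 3(d), form an admissible sequence. Relative compactness follows from (15) and the Arzelà–Ascoli theorem, since $\{G\in X:P(G)\le P(E)\}$ is compact.

To prove closedness, let $r_n(\gamma)$ be the infimum over all $n$-paths $u$ of
$$\operatorname{Dist}(u,\gamma)+\operatorname{dist}(u(0),E)+|\mathcal E_n(u(0))-P(E)|+K_n(u).$$
Choosing near-minimizers shows that $\gamma\in\mathcal F(E)$ if and only if $\lim r_n(\gamma)=0$. Each $r_n$ is $1$-Lipschitz, so this condition is closed.

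(F2) Let $u_n\to\gamma$ and $u_n'\to\gamma'$ be admissible. The glued path costs at most
$$K_n(u_n)+K_n(u_n')+\kappa_n\big(u_n(s-),u_n'(0)\big).$$
Since $\operatorname{dist}(u_n(s-),u_n(s))\le K_n(u_n)$, we have $u_n(s-)\to\gamma(s)$. The last term therefore tends to $0$ by Lemma 5(a).

(F3) Let $u_n\to\gamma$ and $u_n'\to\gamma'$ be admissible. Define an $n$-path $v_n$ as follows. Start from $v_n(0)=u_n(0)\vee u_n'(0)$ and follow $A^n$. At each jump time $t$ of $u_n$ or $u_n'$, impose both as lower bounds:
$$v_n(t)=v_n(t-)\vee u_n(t)\vee u_n'(t).$$
By comparison, $v_n\ge u_n\vee u_n'$ at all times, and the same holds for left limits. Lemma 5(b) gives
$$K_n(v_n)\le K_n(u_n)+K_n(u_n')\to0.$$
By Lemma 5(c), $(v_n)$ is admissible for $E'$. Its limit is the required $\gamma''$. ∎

## 4. The minimum principle and the semigroup

A *selection* is a family of order-preserving maps $S_t:X\to X$ such that $(S_tE)_{t\ge0}\in\mathcal F(E)$ for every $E$. For a selection, (MP) is equivalent to
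$$S_tS_sE\subset S_{s+t}E\qquad\text{for all }s,t\ge0,\ E\in X.\tag{16}$$

Krylov-type selection theorems [CK] require the tail of a trajectory to be a trajectory from its current state. We do not know this for $\mathcal F$, because the approximations may carry excess energy. We use the order instead.

**Proposition 7.** *Some selection satisfies $S_{s+t}=S_tS_s$ for all $s,t\ge0$.*

*Proof.* **Step 1: directed limits.** Let $\{\gamma_i\}\subset\mathcal F(E)$ be nonempty and directed downward. The closures of the sets $\{\gamma_j:\gamma_j\le\gamma_i\}$ have the finite intersection property. By (F1) they have a common point $\gamma\in\mathcal F(E)$. Inclusions pass to limits, so for each $t$ the set $\gamma(t)$ is the greatest lower bound of the sets $\gamma_i(t)$. The analogous statement holds for families directed upward.

Order selections by pointwise inclusion. It follows that the pointwise infimum of a nonempty, downward directed family of selections is a selection.

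**Step 2: a selection satisfying (MP).** By (F3) with $E'=E$, the set $\mathcal F(E)$ is directed upward. By Step 1 it has a greatest element $(M_tE)_{t\ge0}$. By (F3), each $M_t$ preserves order. By (F2), following the orbit of $E$ until time $s$ and then the orbit of $M_sE$ gives an element of $\mathcal F(E)$. Hence $M_tM_sE\subset M_{s+t}E$.

**Step 3: a minimal one.** Let $\mathfrak S$ be the set of selections satisfying (16). It contains $M$. If $\{S^i\}$ is a nonempty chain in $\mathfrak S$ with infimum $S$, then for every $i$,
$$S_tS_sE\subset S^i_tS_sE\subset S^i_tS^i_sE\subset S^i_{s+t}E.$$
So $S\in\mathfrak S$. By Zorn's lemma, $\mathfrak S$ has a minimal element, which we now call $S$.

**Step 4: minimality forces equality in (16).** For a finite set $\pi\subset(0,\infty)$, define
$$S^\pi_t=S_{t-t_k}S_{t_k-t_{k-1}}\cdots S_{t_1},$$
where $t_1<\dots<t_k$ are the points of $\pi\cap(0,t]$. If there are none, put $S_t^\pi=S_t$. By (F2), $S^\pi$ is a selection.

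Adding a point to $\pi$ either leaves $S_t^\pi$ unchanged or replaces a factor $S_{a+b}$ by $S_aS_b$. By (16) and order preservation, this can only decrease $S^\pi$. So the family $\{S^\pi\}$ is directed downward, and $R=\inf_\pi S^\pi$ is a selection with $R\le S$.

Fix $s>0$ and $\pi$, and let $\pi'=\{r-s:r\in\pi,\ r>s\}$. Then
$$S^\pi_{s+t}E\supset S^{\pi\cup\{s\}}_{s+t}E=S^{\pi'}_tS^\pi_sE\supset S^{\pi'}_tR_sE\supset R_tR_sE.$$
Taking the infimum over $\pi$ shows that $R\in\mathfrak S$; the case $s=0$ is trivial. By minimality, $R=S$. Therefore
$$S_{s+t}E=R_{s+t}E\subset S^{\{s\}}_{s+t}E=S_tS_sE.$$
Together with (16), this proves the proposition. ∎

This selection has properties 1 and 2 of Theorem 1. It remains to prove property 3. Fix $E\in X$ and put $E_t=S_tE$.

## 5. Convergence of the energies

We can now use Ilmanen's restarting idea. Limits in $k$ are ordinary limits.

**Proposition 8.** *There are $n_k\uparrow\infty$ and $n_k$-paths $v_k$ such that $K_{n_k}(v_k)\to0$, $v_k(t)\to E_t$ for every $t$, and*
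$$\mathcal E_{n_k}(v_k(t))\to P(E_t)$$
*for $t=0$ and for all but countably many $t>0$.*

*Proof.* By the semigroup property, $(E_{s+t})_{t\ge0}\in\mathcal F(E_s)$ for every $s$. By (15), $t\mapsto P(E_t)$ is therefore nonincreasing.

Fix $k$. For $i=0,\dots,k^2$, take a sequence admissible for $E_{i/k}$ with limit $(E_{i/k+t})_{t\ge0}$. Glue these sequences at the times $i/k$. By (F2), we obtain a sequence $(u_n)$ admissible for $E$, with limit $(E_t)$, such that
$$\lim_{\mathcal U}\mathcal E_n(u_n(i/k))=P(E_{i/k})\qquad(0\le i\le k^2).$$
Hence we can choose $n_k>n_{k-1}$ so that, for $v_k=u_{n_k}$, each of
$$\operatorname{Dist}(v_k,E_\cdot),\qquad K_{n_k}(v_k),\qquad\max_{0\le i\le k^2}\big|\mathcal E_{n_k}(v_k(i/k))-P(E_{i/k})\big|$$
is at most $1/k$. By (13), for $t\le k$,
$$\mathcal E_{n_k}(v_k(t))\le P(E_{\lfloor kt\rfloor/k})+2/k.$$
The right side tends to $P(E_t)$ at $t=0$ and at each continuity point of this monotone function. Lemma 3(b) gives the matching lower bound. ∎

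## 6. Passage to the limit

Given Proposition 8, the argument follows the conditional proofs in [LM, LaS, LStU]. We give it in full because our paths have jumps and our assumptions on $\sigma,m$ are weaker.

Fix $T>0$ and let $Q=\mathbb R^d\times[0,T]$. We drop the index $k$ and write
$$v=v_k,\quad n=n_k,\quad e=e_n(v),\quad p=-\nabla v,\quad\theta=p/|p|,\quad w=\Psi(v).$$
Where $p=0$, let $\theta$ be a fixed unit vector.

By (13) and (7), $\sqrt\varepsilon\,\dot v$ is bounded in $L^2(Q)$, $\sqrt\varepsilon\,p$ is bounded in $L^2_{\rm loc}(Q)$, and $e-\bar e_n(v)\to0$ in $L^1_{\rm loc}(Q)$. In particular,
$$\frac\varepsilon n(1+|p|)(|p|+|\dot v|)\to0\quad\text{in }L^1_{\rm loc}(Q).$$
By (5), we may therefore replace $DF_n(p)$ by $|p|\sigma(\theta)D\sigma(\theta)$, and $\beta_n(p)|p|$ by $\beta(\theta)|p|$, in the integrals below.

**Step 1: equipartition.** By Proposition 8, Lemma 3(c) and dominated convergence, $e\,dx\,dt\rightharpoonup\sigma(\nu)\mu$ on $Q$. On the other hand, lower semicontinuity and Fatou's lemma give
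$$\liminf\int_Q\psi\,\sigma(-\nabla w)\ge\int_Q\psi\,\sigma(\nu)\,d\mu\qquad\text{for }0\le\psi\in C_c(Q).$$
Comparing with (7), we obtain
$$\rho\to0\ \text{ in }L^2_{\rm loc}(Q),\qquad\sigma(-\nabla w)\,dx\,dt\rightharpoonup\sigma(\nu)\mu.\tag{17}$$

**Step 2: normals.** Along a subsequence, the measures
$$f\mapsto\int_Qf(x,t,\theta)\,|\nabla w|\,dx\,dt$$
on $Q\times\mathbb S^{d-1}$ converge weakly to a measure $\Lambda$. We have $\theta|\nabla w|=-\nabla w\rightharpoonup\nu\mu$. Together with (17), this gives
$$\int\xi(x,t)\cdot\theta\,d\Lambda=\int_Q\xi\cdot\nu\,d\mu,\qquad\int\psi(x,t)\sigma(\theta)\,d\Lambda=\int_Q\psi\,\sigma(\nu)\,d\mu$$
for $\xi,\psi\in C_c(Q)$. So $\Lambda$ is finite, and both identities extend to bounded Borel $\xi,\psi$.

Extend $\nu$ to a Borel unit vector field on $Q$, and take $\xi=D\sigma(\nu)$, $\psi=1$. Since $D\sigma(\nu)\cdot\nu=\sigma(\nu)$,
$$\int\big(\sigma(\theta)-D\sigma(\nu)\cdot\theta\big)\,d\Lambda=0.$$
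By strict convexity, the integrand is positive unless $\theta=\nu$. Hence $\theta=\nu$ holds $\Lambda$-almost everywhere, and $\Lambda=\mu\otimes\delta_\nu$.

By (17), $\varepsilon|p|^2\sigma(\theta)-|\nabla w|=\sqrt\varepsilon|p|\,\rho\to0$ in $L^1_{\rm loc}$. Thus, for every $f\in C_c(Q\times\mathbb S^{d-1})$,
$$\int_Qf(x,t,\theta)\,\varepsilon|p|^2\to\int_Qf(x,t,\nu)\,\frac{d\mu}{\sigma(\nu)}.\tag{18}$$

**Step 3: velocity.** Along a further subsequence, the signed measures $f\mapsto\int_Qf(x,t,\theta)\,\varepsilon|p|\dot v$ converge weakly. By Cauchy–Schwarz and (18), the limit is bounded by a constant times $\|f(\cdot,\cdot,\nu)\|_{L^2(\mu)}$. The Riesz representation theorem gives $V\in L^2(Q,\mu)$ with
$$\int_Qf(x,t,\theta)\,\varepsilon|p|\dot v\to\int_Qf(x,t,\nu)\,V\,\frac{d\mu}{\sigma(\nu)}.\tag{19}$$

Let $g,\phi\in C_c(Q)$ with $\phi\ge0$. From $\dot v^2\ge2g|p|\dot v-g^2|p|^2$, (18), (19) and $\beta/\sigma=1/m$, we get
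$$\liminf\int_Q\phi\,\varepsilon\beta_n(p)\dot v^2\ge\int_Q\phi\,\frac{2gV-g^2}{m(\nu)}\,d\mu.$$
Letting $g\to V$ in $L^2(Q,\mu)$ gives
$$\liminf\int_Q\phi\,\varepsilon\beta_n(p)\dot v^2\ge\int_Q\phi\,\frac{V^2}{m(\nu)}\,d\mu.\tag{20}$$

**Step 4: conditions (1)–(4) for $s=0$, $t=T$.**

*Condition (1).* Between jumps,
$$\partial_tw=\sigma(\theta)\,\varepsilon|p|\dot v-\rho\sqrt\varepsilon\,\dot v.$$
By (17) and (19), the right side converges weakly to $V\mu$. The jumps change $\int\zeta w\,dx$ by a total of at most $\|e^{|x|}\zeta\|_\infty K_n(v)$, which tends to $0$. Since $w(t)\to\chi_{E_t}$ for every $t$, (1) follows.

*Condition (2).* By (10),
$$\int_Q\big(e\operatorname{div}\xi-\varepsilon\,p\cdot\nabla\xi\,DF_n(p)\big)=-\int_Q\varepsilon\beta_n(p)\,\dot v\;p\cdot\xi.$$
By Step 1, (18) and (19), this converges to (2).

*Condition (3).* Choose $L>0$ with $\phi(\cdot,t)/L\in\Phi$ for all $t\in[0,T]$. Multiply (9) by $\phi$ and integrate between jumps; Lemma 4 justifies this up to the left endpoints. The jumps increase the weighted energy by a total of at most $LK_n(v)$. Hence
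$$\Big[\mathcal E_n(v(t);\phi(\cdot,t))\Big]_{t=0}^T\le\int_Q\Big(e\,\partial_t\phi+\varepsilon\dot v\,DF_n(p)\cdot\nabla\phi-\phi\,\varepsilon\beta_n(p)\dot v^2\Big)+LK_n(v).$$
On the left, use Lemma 3(b) at time $T$ and Lemma 3(c) at time $0$. On the right, use Step 1, (19) and (20). This gives (3).

*Condition (4).* Use (13), Lemma 3(b), and (20) with $\phi\uparrow1$.

**Step 5: all pairs of times.** Identity (1) says that $\partial_t\chi_{E_t}=V\mu$ in distributions. So $V$ is determined by the curve $(E_t)$, and depends neither on $T$ nor on the subsequences. By (4), $V\in L^2(\mu)$ globally.

For $s>0$, apply Steps 1–4 to the initial set $E_s$, whose orbit is $(E_{s+t})_{t\ge0}$. By the same uniqueness, its velocity is $V(\cdot,s+\cdot)$. This gives (1)–(4) for all $0\le s<t$, and Theorem 1 is proved. ∎

## 7. Proof of Corollary 2

Let $\sigma=m=|\cdot|$. Test (2) with products of functions of time and a countable dense family of vector fields. This shows that, for almost every $t$, the multiplicity-one varifold of $\partial^*E_t$ has mean curvature vector $V\nu$. Then (3) is Brakke's inequality.

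(a) Brakke's regularity theorem [Br, KT, T] states that a unit-density Brakke flow is, for almost every $t$, smooth in a space-time neighbourhood of $\mathcal H^{d-1}$-almost every point of its support at time $t$. Apply it to the flow of Theorem 1.

(b) For $j\in\mathbb Z$, put $E^j=\{u_0\ge j\}$ and $E^j_t=S_tE^j$. Denote the associated measure, normal and velocity by $\mu^j,\nu^j,V^j$. The coarea formula gives $\sum_jP(E^j)=|Du_0|(\mathbb R^d)<\infty$. By (1), (4) and Cauchy–Schwarz,
$$|E^j_s\,\triangle\,E^j_t|\le\int_{Q_{s,t}}|V^j|\,d\mu^j\le P(E^j)\sqrt{t-s}.$$
Hence
$$u_t=\sum_{j\ge1}\chi_{E^j_t}-\sum_{j\le0}\big(1-\chi_{E^j_t}\big)$$
converges in $L^1$, depends continuously on $t$, and belongs to $BV(\mathbb R^d\times(0,T))$ for every $T$.

Since $S_t$ preserves order, the sets $E^j_t$ are nested. Thus $\{u_t\ge j\}=E^j_t$, and the coarea formula gives
$$|Du_t|=\sum_j\mu_{E^j_t}.$$
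This is the weight of an integral varifold. For almost every $t$, its mean curvature $\mathbf H$ satisfies
$$\mathbf H\,|Du_t|=\sum_jV^j\nu^j\mu_{E^j_t},\qquad|\mathbf H|^2|Du_t|\le\sum_j(V^j)^2\mu_{E^j_t},$$
the second relation by Cauchy–Schwarz. Summing (3) over $j$ gives Brakke's inequality for $|Du_t|$. ∎

## References

[ADMS] C. A. Antonini, A. De Rosa, M. Morini, S. Stuvard, *Elliptic regularization for anisotropic mean curvature flow*, arXiv:2611.27789.

[BK] R. Bamler, B. Kleiner, *On the multiplicity one conjecture for mean curvature flows of surfaces*, arXiv:2312.02106.

[Bo] G. Bouchitté, *Singular perturbations of variational problems arising from a two-phase transition model*, Appl. Math. Optim. 21 (1990).

[Br] K. Brakke, *The Motion of a Surface by its Mean Curvature*, Princeton University Press, 1978.

[CK] J. Cardona, L. Kapitanski, *Semiflow selection and Markov selection theorems*, arXiv:1707.04778.

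[CP] G. Carlier, C. Poon, *On the total variation Wasserstein gradient flow and the TV-JKO scheme*, ESAIM Control Optim. Calc. Var. 25 (2019).

[DL] G. De Philippis, T. Laux, *Implicit time discretization for the mean curvature flow of mean convex sets*, Ann. Sc. Norm. Super. Pisa 21 (2020).

[DS] D. De Gennaro, S. Stuvard, *The Brakke-BV structure of flat flows*, arXiv:2610.15511.

[ES] L. C. Evans, J. Spruck, *Motion of level sets by mean curvature IV*, J. Geom. Anal. 5 (1995).

[HL] S. Hensel, T. Laux, *A new varifold solution concept for mean curvature flow: convergence of the Allen–Cahn equation and weak-strong uniqueness*, J. Differential Geom. (2025).

[I] T. Ilmanen, *Elliptic regularization and partial regularity for motion by mean curvature*, Mem. Amer. Math. Soc. 108 (1994).

[IW] T. Ilmanen, B. White, *Fattening in mean curvature flow*, Ars Inven. Anal. (2025).

[KT] K. Kasai, Y. Tonegawa, *A general regularity theory for weak mean curvature flow*, Calc. Var. PDE 50 (2014).

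[LaS] T. Laux, T. Simon, *Convergence of the Allen–Cahn equation to multiphase mean curvature flow*, Comm. Pure Appl. Math. 71 (2018).

[LiS] K. Lin, F. Santambrogio, *Existence of a solution of the TV Wasserstein gradient flow*, arXiv:2601.22847.

[LM] S. Luckhaus, L. Modica, *The Gibbs–Thompson relation within the gradient theory of phase transitions*, Arch. Rational Mech. Anal. 107 (1989).

[LS] S. Luckhaus, T. Sturzenhecker, *Implicit time discretization for the mean curvature flow equation*, Calc. Var. PDE 3 (1995).

[LStU] T. Laux, K. Stinson, C. Ullrich, *Diffuse-interface approximation and weak-strong uniqueness of anisotropic mean curvature flow*, arXiv:2212.11939.

[LSU] O. Ladyženskaja, V. Solonnikov, N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.

[M] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge University Press, 2012.

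[ST] S. Stuvard, Y. Tonegawa, *On the existence of canonical multi-phase Brakke flows*, arXiv:2109.14415.

[T] Y. Tonegawa, *A second derivative Hölder estimate for weak mean curvature flow*, Adv. Calc. Var. 7 (2014).

[UL] A. Ullrich, T. Laux, *Generic level sets in mean curvature flow are BV solutions*, J. Geom. Anal. (2024), arXiv:2301.01097.
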